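\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}{Example}[section]
\numberwithin{equation}{section}

\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\partial}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}

\begin{document}

\title{Failure of unique continuation and of finite time controllability for the anisotropic Maxwell system}
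\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the unique continuation theorems of Robbiano and Tataru do not extend to Maxwell's equations in general anisotropic media. We construct a smooth, time independent, lossless and nonmagnetic medium, arbitrarily close to the vacuum in $C^\infty$, with the following property: for every $T$ there is a smooth wave which, for $|t|<T$, vanishes on one side of a fixed flat surface and has that surface in its support. As a consequence, every compact oriented $3$--manifold with boundary carries a smooth medium for which approximate controllability from the whole boundary fails in every finite time, with a defect of infinite dimension.
\end{abstract}

\section{Introduction}

Electromagnetic waves in a lossless medium, filling a domain in $\R^3$ or a compact oriented Riemannian $3$--manifold $M$, are governed by the equations
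\begin{equation}\label{eq_max}
\curl E=-\mu\,\p_tH,\qquad \curl H=\epsilon\,\p_tE,\qquad \div(\epsilon E)=\div(\mu H)=0 .
\end{equation}
The permittivity $\epsilon$ and the permeability $\mu$ will always be $C^\infty$--smooth, real, symmetric, positive definite, and independent of time. The dynamical inverse problem asks for $M$, $\epsilon$ and $\mu$, given the map $n\times E\mapsto n\times H$ on $\p M$. The principal tool for problems of this kind is the boundary control method \cite{Bel}. It relies on approximate controllability in finite time, which is dual to unique continuation across time-like surfaces.

For the scalar wave equation with time independent coefficients, Robbiano \cite{Rob} proved that a wave which vanishes in an open set for a long enough finite time must vanish identically. Tataru \cite{Tat} obtained unique continuation across every noncharacteristic surface, see also \cite{Hor97,RobZui} and the survey \cite{LauLea}. Eller, Isakov, Nakamura and Tataru \cite{EINT} treated the isotropic Maxwell system. The result also holds when $\epsilon$ is a scalar multiple of $\mu$, and Kurylev, Lassas and Somersalo \cite{KLS} used it to solve the inverse problem in that case.

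For arbitrary $\epsilon$ and $\mu$, Krupchyk, Kurylev and Lassas \cite{KKL} recovered the Betti numbers of $M$ from measurements over an infinite time interval. They identified the lack of a Tataru type theorem as the main obstacle to going further. There were good reasons to hope for such a theorem. For analytic coefficients it follows from Holmgren's theorem, and under multiplier conditions on the coefficients one even has observability \cite{Ell}. Moreover, time-harmonic solutions have the unique continuation property in every smooth anisotropic medium \cite{EllYam,NguWan}, so that a nonzero wave of finite energy cannot vanish in an open set for all time.

In this paper we show that the missing theorem is false. It fails already for $\mu=I$ and $\epsilon$ arbitrarily close to $I$, and it cannot be rescued by observing for a longer finite time. Consequently, no finite interval can replace the infinite one in the approximate controllability of the general anisotropic system. We do not obtain nonuniqueness in the inverse problem itself. What we prove is that the controllability property behind the boundary control method is absent.

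The defect of controllability found here is different from that of Belishev and Glasman \cite{BelGla}, which has topological origin, is finite dimensional, and disappears for large times. The closest earlier constructions are the counterexamples to uniqueness in the Cauchy problem of Pli\'s \cite{Pli}, H\"ormander \cite{Hor75}, and Alinhac and Baouendi \cite{AliBao}, see also \cite{LLZ}. From them we take the idea of gluing a chain of exponential solutions near a double complex characteristic. In those constructions a coefficient is finally defined by dividing the error by the solution, so for a wave equation it depends on time. We cannot do this. Nor can we use a single frequency, in view of \cite{EllYam}.

Our proof has three ingredients. First, in a thin layer of a twisted birefringent medium, such a chain at a frequency of size $\La$ decays like $\exp(-\La^{1+c})$. Second, one small time independent perturbation of $\epsilon$ repairs the gluing errors for more than $\La$ different frequencies at once. This is the main step. It is a quantitative version of the use of Lie brackets and polynomial interpolation in the control of ensembles \cite{LiKha,ABS}, combined with linearization around an auxiliary perturbation, as in Coron's return method \cite{Cor}. Third, on a bounded time interval any signal can be rewritten in terms of frequencies above $2\La$, at the price of a factor $e^{C\La}$. The error left by one layer can therefore be passed on to the next, and the layers accumulate at a surface.

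The paper is organized as follows. Section 2 contains the setting, the main results, and two examples. The counterexample to unique continuation is constructed in Section 3, and the result on controllability is proved in Section 4.

\section{Preliminaries and statement of the main results}

\subsection{Maxwell's equations on a manifold}

Let $(M,g_0)$ be a smooth compact connected oriented Riemannian $3$--manifold with nonempty boundary. When $E$ and $H$ are regarded as $1$--forms, \eqref{eq_max} depends on $(g_0,\epsilon,\mu)$ only through two Riemannian metrics $g_\epsilon$ and $g_\mu$, whose Hodge operators give the constitutive relations. For a fixed $g_0$, every pair of metrics arises in this way, see \cite[Section 2.1]{KKL}.

With the boundary condition $n\times e=0$, the operator
\[
D(e,h)=(\epsilon^{-1}\curl h,\ \mu^{-1}\curl e)
\]
is self-adjoint in $L^2$ with the energy inner product, and its nonzero spectrum is discrete. If $\mu=I$, the squares of the nonzero eigenvalues are the eigenvalues of the form $(\epsilon^{-1}\curl h,\curl h)$ on $(\ker\curl)^\perp$. By the min--max principle and Weyl's law for $\epsilon=I$, counting multiplicities,
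\begin{equation}\label{eq_weyl}
\#\{\la\in\operatorname{spec}D:\ 0<|\la|\le\La\}\le C\La^3,\qquad \La\ge1,
\end{equation}
uniformly for $1/2\le\epsilon\le2$. The same bound holds uniformly on flat slabs of thickness at most $1$ over the torus $\T^2=(\R/2\pi\Z)^2$.

In Section 4 we use the following consequence of \cite{EllYam}, see also \cite{NguWan}: a solution of $\curl e=\la\mu h$, $\curl h=\la\epsilon e$, $\la\ne0$, on a connected open set is zero if it vanishes in a nonempty open subset.

\subsection{Unique continuation}

Let $\Omega$ be the solid torus obtained from $\T^2\times[-1,2]$, with coordinates $(x,s)=(x_1,x_2,s)$, by collapsing the $x_2$--circles at $s=2$. We give it the metric $dx_1^2+f(s)^2dx_2^2+ds^2$, where $f$ is smooth, $f=1$ on $[-1,1]$, $f>0$ on $[-1,2)$, and $f=2-s$ near $s=2$. Thus $\p\Omega=\{s=-1\}$, and the collar $\T^2\times[-1,1]$ is flat.

\begin{thm}\label{thm_main}
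There is a smooth permittivity $\epsilon$ on $\Omega$, equal to $I$ outside $\{0<s<1\}$, with the following property. For every $T>0$ there is a real solution $(E,H)\in C^\infty(\Omega\times(-T,T))$ of \eqref{eq_max}, with $\mu=I$, such that
\[
\{s=0\}\subset\supp\,(E,H)(\cdot,t)\subset\{s\ge0\}\qquad\text{for all }|t|<T .
\]
One can take $\epsilon-I$ in any given neighborhood of zero in $C^\infty$.
\end{thm}

\subsection{Boundary control}

For a smooth compactly supported tangential field $f$ on $\p M\times\R_-$, let $u^f=(E,H)$ be the solution of \eqref{eq_max} with $n\times E=f$ which vanishes for large negative $t$. For $0<T\le\infty$, let $\cR_T$ be the closure in $L^2$ of
\[
\{u^f(0):\ \supp f\subset\p M\times(-T,0)\}.
\]
If $\epsilon$ is a scalar multiple of $\mu$, then $\cR_T=\cR_\infty$ for large $T$, by the unique continuation theorem used in \cite{KLS}.

\begin{thm}\label{thm_control}
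On every $(M,g_0)$ there are smooth $\epsilon$ and $\mu$, equal to $I$ near $\p M$, such that $\cR_T$ has infinite codimension in $\cR_\infty$ for every $T<\infty$.
\end{thm}

\subsection{Examples}

\begin{exmp}
Lifting the collar of $\Omega$ to $\R^2\times(-1,1)$, we obtain a smooth nonmagnetic dielectric in Euclidean space, which is the vacuum for $x_3\le0$. For each $T$ it carries a wave which vanishes for $x_3\le0$, $|t|<T$, but not near any point of the plane $x_3=0$.
\end{exmp}

\begin{exmp}
In \cite{KKL} the system \eqref{eq_max} is completed to a symmetric hyperbolic system of Dirac type, with elliptic spatial part. Our waves solve that system, with the two auxiliary components equal to zero. Hence unique continuation fails for it across the noncharacteristic surface $\{s=0\}$, although its coefficients are smooth and independent of time.
\end{exmp}

\section{Proof of Theorem \ref{thm_main}}

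Throughout this section $\mu=I$, and $\La$ is a large parameter. All estimates are asserted for sufficiently large $\La$, and $C$ denotes constants independent of $\La$. No attempt has been made to optimize the numerical exponents.

\subsection{Reduction to a system in the normal variable}

Set
\[
\cM(E,H)=(\epsilon\p_tE-\curl H,\ \p_tH+\curl E),\qquad
P_z(e,h)=(\curl h-z\epsilon e,\ \curl e-zh),
\]
and
\[
S_z(t)(e,h)=(e\cos zt,\,-h\sin zt),\qquad \widetilde S_z(t)(e,h)=(e\sin zt,\,h\cos zt).
\]
Then
\begin{equation}\label{eq_MS}
\cM S_zv=\widetilde S_zP_zv,\qquad z\in\mathbb C .
\end{equation}

All our media will be invariant under the orientation preserving isometries $x\mapsto-x$ and $x\mapsto x+(\pi,0)$ of $\Omega$. All fields and sources will change sign under both. In the collar, this means that tangential components are cosine series and normal components are sine series in $x$, with frequencies in
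\[
\Z^2_o=\{\xi\in\Z^2:\ \xi_1\text{ odd}\}.
\]
In such series we identify $\xi$ and $-\xi$.

In the collar we take $\epsilon=\diag(a,c^{-1})$, where $a$ is a $2\times2$ matrix. For $q\in\R^2$ put $q^\perp=(-q_2,q_1)$. In this paragraph $\nabla$, $\div$ and $\rot q=\p_1q_2-\p_2q_1$ act in $x$ only. To a function $\psi=(q,p)$ with values in $\R^2\times\R^2$ we associate the field
\[
v_\la[\psi]=\big((q,\ \la^{-1}c\div p),\ (p^\perp,\ \la^{-1}\rot q)\big).
\]
Since $\curl(q,q_3)=((\p_sq-\nabla q_3)^\perp,\rot q)$, we have
\begin{equation}\label{eq_PL}
P_\la v_\la[\psi]=\iota\cL_\la\psi,\qquad \iota(q,p)=((-p,0),(q^\perp,0)),
\end{equation}
where
\[
\cL_\la\psi=\big(\p_sq-\la p-\la^{-1}\nabla(c\div p),\ \ \p_sp+\la aq+\la^{-1}(\nabla\rot q)^\perp\big).
\]

For $2\times2$ matrices $S=S^T$ and $\Theta$, write
\[
X[S]=\begin{pmatrix}0&0\\S&0\end{pmatrix},\qquad
Y[S]=\begin{pmatrix}0&S\\0&0\end{pmatrix},\qquad
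K[\Theta]=\begin{pmatrix}\Theta&0\\0&-\Theta^T\end{pmatrix}.
\]
These matrices span the simple Lie algebra $\g=\mathfrak{sp}(4,\R)$. Replacing $a$ by $a+mI$, with a scalar function $m$, replaces $\cL_\la$ by $\cL_\la+\la mX[I]$.

We call the medium \emph{layered} if $a$ and $c$ depend only on $s$. In that case $\cL_\la(V(s)\cos\xi\cdot x)=(V'-AV)\cos\xi\cdot x$, where
\begin{equation}\label{eq_A}
\begin{gathered}
A=A(s;\la,\xi)=Y[B]+X[Q],\\
B=\la-\la^{-1}c\,\xi\xi^T,\qquad Q=\la^{-1}(|\xi|^2-\xi\xi^T)-\la a .
\end{gathered}
\end{equation}
Where $\epsilon$ is scalar, $A^2=|\xi|^2-\epsilon\la^2$.

\subsection{Simultaneous correction of many solutions}

A family $(\la_n,\xi_n)\in[\La/3,4\La]\times\Z_o^2$, $1\le n\le L$, will be called \emph{admissible} if
\begin{itemize}
\item[(i)] $L\le\La^2$, $|\xi_n|\le\La^2$, and $|\la_n-\la_{n'}|\ge\La^{-1}$ for $n\ne n'$;
\item[(ii)] each coordinate of $\xi_n$ takes at most $\La^{0.42}$ values, and no vector occurs more than $\La^{0.42}$ times among the $\xi_n$.
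\end{itemize}
A \emph{short interval} is an interval $J=[s_0-\La^{-10},s_0+\La^{-10}]$. We denote its left endpoint by $s_-$ and put $J^-=(s_-,s_0)$. For a cosine series $f=\sum f_\eta(s)\cos\eta\cdot x$ with continuous coefficients on $J$, let
\[
\|f\|_*=\sum_\eta e^{|\eta|/\La^2}\sup_J|f_\eta| .
\]
This norm is submultiplicative. A perturbation of the medium is \emph{negligible} if its $C^k$ norm is at most $C_k\exp(-\La^{0.4})$ for every $k$.

\begin{prop}\label{prop_corr}
Consider a layered medium on a short interval $J$, with $c$ constant, $1/2\le\epsilon\le2$ and $|a'|\le1$. After a negligible layered perturbation supported in $J^-$, the medium has the following property.

Let $(\la_n,\xi_n)$ be any admissible family, and let $U_n=V_n(s)\cos\xi_n\cdot x$ be real solutions of $\cL_{\la_n}U_n=0$ with $|V_n(s_0)|=1$. Let $y_n$ and $f_n$ be real, with
\[
\|y_n\|_*,\ \|f_n\|_*\le\exp(-\La^{0.93}).
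\]
Then there are a negligible real invariant function $m\in C_0^\infty(\T^2\times J^-)$, and real $w_n$ with $\|w_n\|_*\le1$, such that for all $n$,
\begin{equation}\label{eq_corr}
\big|\cL_{\la_n}w_n+\la_nmX[I](U_n+y_n+w_n)-f_n\big|\le e^{-\La^2}\quad\text{on }\T^2\times J.
\end{equation}
The $w_n$ are trigonometric polynomials in $x$, are $C^1$ in $s$, and vanish at both endpoints of $J$.
\end{prop}

It will be important that the layered perturbation is chosen before the family. The proof needs two lemmas.

Fix an admissible family and $k\in\Z^2$, with $k_1$ even and $|k|\le2\La^4$. Multiplication by $\cos k\cdot x$ sends the mode $\xi_n$ to the modes $\xi_n\pm k$. We call the pairs $(\la_n,\xi_n)$ and $(\la_n,\xi_n\pm k)$ \emph{sites}, and the pairs $(n,\eta)$ with $\eta=\xi_n\pm k$ \emph{links}. Here vectors are taken up to sign. Let $\E=\bigoplus\E_{n,\eta}$ be the Euclidean sum over the links, where
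\[
\E_{n,\eta}=\R^{4\times4}\ \text{ if }\eta\ne\pm\xi_n,\qquad \E_{n,\eta}=\g\ \text{ if }\eta=\pm\xi_n .
\]
Let $Z^0\in\E$ have all its components equal to $X[I]$. A $\g$--valued function $G(\la,\xi)$, even in $\xi$, acts on $\E$ by
\[
(\widehat GZ)_{n,\eta}=G(\la_n,\eta)Z_{n,\eta}-Z_{n,\eta}G(\la_n,\xi_n),
\]
and $G\mapsto\widehat G$ preserves brackets. Given $s_*\in J$, consider the seven \emph{generators}
\begin{equation}\label{eq_gen}
\la X[S],\qquad \la^{-1}Y[\xi\xi^T],\qquad [A(s_*),\la X[S]]=K[(\la^2-c\,\xi\xi^T)S].
\end{equation}
Here $A$ refers to the unperturbed medium, and $S$ is one of $E_{11}$, $E_{22}$, $E_{12}+E_{21}$, the $E_{ij}$ being the matrix units. Put $N=\lfloor\La^{0.43}\rfloor$.

\begin{lem}\label{lem_alg}
Every $Z\in\E$ with $|Z|\le1$ is a linear combination of vectors $\widehat G_1\cdots\widehat G_lZ^0$, with $l\le N$ and generators $G_i$, such that the absolute values of the coefficients add up to at most $e^N$.
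\end{lem}

\begin{proof}
Call a function $G$ \emph{cheap} if it is a linear combination of iterated brackets of at most $C\La^{0.42}$ generators, and the absolute values of the coefficients add up to at most $\exp(C\La^{0.42}\log\La)$. We first show that for every site $(\la_0,\eta)$ and every $G_0\in\g$ with $|G_0|\le1$, some cheap function equals $G_0$ at this site and vanishes at all the others.

Brackets of the first two kinds of generators give $K[\xi\xi^TS]$. Together with the third kind, they give $K[\la^2S]$. We have
\[
[K[\Theta],X[S]]=-X[\Theta^TS+S\Theta].
\]
Hence the brackets with $K[\la^2I]$ and $K[\xi\xi^TE_{11}]$ multiply $X[E_{11}]$ by $-2\la^2$ and $-2\xi_1^2$, respectively. The bracket with $K[\xi\xi^T(E_{12}+E_{21})]$, followed by the bracket with $K[\la^2(E_{11}-E_{22})]$, multiplies it by $4\la^2\xi_1\xi_2$. Using these operations, multiply $\la X[E_{11}]$ by all of the following factors:
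\begin{itemize}
\item $\xi_1^2-u$, where $u\ne\eta_1^2$ is a value of $\xi_1^2$ at a site;
\item $\la^2(\xi_1\xi_2-u)$, where $u\ne\eta_1\eta_2$ is a value of $\xi_1\xi_2$ at a site with $\xi_1^2=\eta_1^2$;
\item $\la^2-u$, where $u\ne\la_0^2$ is a value of $\la^2$ at a site with $\xi=\pm\eta$.
\end{itemize}
By admissibility there are at most $15\La^{0.42}$ factors. Their coefficients are at most $\La^C$, and each factor has modulus at least $1/2$ at $(\la_0,\eta)$. Since $\eta_1\ne0$, their product vanishes at all other sites. This proves the claim for $G_0=X[E_{11}]$.

At the site $(\la_0,\eta)$ itself, we have all $X[S]$ and $K[S]$ with symmetric $S$ at our disposal, and commutators give all $K[\Theta]$. Since $\eta\ne0$, at most two brackets of these with $Y[\eta\eta^T]$ give all $Y[S]$. Thus a fixed basis of $\g$ is obtained at this site from brackets of bounded length, with coefficients at most $\La^C$. Taking brackets with a function supported at one site preserves that support. As $\g$ is simple, the claim follows for every $G_0$.

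Now let $(n,\eta)$ be a link with $\eta\ne\pm\xi_n$. The site $(\la_n,\eta)$ occurs in no other link. A function supported there annihilates all other components of $Z^0$, and multiplies this one from the left by an arbitrary element of $\g$. After that, functions supported at $(\la_n,\xi_n)$ multiply it from the right. Nonempty products of elements of $\g$ span the simple algebra $\R^{4\times4}$, and $X[I]\ne0$. So linear combinations of products of boundedly many cheap operators produce all of $\E_{n,\eta}$ from $Z^0$.

If $\eta=\pm\xi_n$, functions supported at $(\la_n,\xi_n)$ act on $\E_{n,\eta}=\g$ by the adjoint representation, and produce all of $\g$ from $X[I]$. They may leave a bounded component at the other link with the same $n$, which is removed by the preceding case.

Finally, there are at most $2\La^2$ links, a bracket of length $l$ expands into at most $2^l$ products, and $C\La^{0.42}\log\La\le N$.
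\end{proof}

Let $\Phi(s,s')$ be the propagator of $\p_s-\widehat A(s)$ on $\E$, from $s'$ to $s$. As $\|\widehat A\|\le C\La^7$, it is $I+O(\La^{-3})$ on $J$, also after a negligible perturbation. Put
\[
\nu=\exp(-\La^{0.44}),\qquad \rho=\exp(-\La^{0.45}).
\]
Starting at $s_-$, mark $9^N$ consecutive \emph{blocks}, each made of $N+1$ \emph{cells} of length $\nu$. They fit in the left half of $J$. Fix a nonnegative function in $C_0^\infty(0,1)$, and rescale it to a bump $\phi$ of integral $1$ in each cell. Let $\phi_b$ be the bump in the last cell of block $b$.

\begin{lem}\label{lem_random}
There is a negligible layered perturbation, supported in $J^-$, after which the following holds for all admissible families and all $k$ as above. Every $Z\in\E$ can be written as
\[
Z=\sum_bt_bZ_b,\qquad Z_b=\int\phi_b(s)\Phi(s_-,s)Z^0\,ds,\qquad \sum_b|t_b|\le\exp(\La^{0.89})|Z| .
\]
\end{lem}

\begin{proof}
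By duality, it suffices to arrange that
\begin{equation}\label{eq_dual}
\max_b|y(Z_b)|\ge\exp(-\La^{0.89})
\end{equation}
for every linear functional $y$ of norm $1$ on $\E$.

In each of the first $N$ cells of each block, choose independently and uniformly one of eight options: do nothing, add $\rho\phi S$ to $a$, add $\rho\phi$ to $c$, or add $\rho\phi'S$ to $a$, with $S$ as in \eqref{eq_gen}. The $C^k$ norm of the perturbation is at most $C_k\rho\nu^{-k-2}$, so it is negligible.

Consider a block with left endpoint $s_*$. The seven nontrivial options correspond to the generators $G$ in \eqref{eq_gen}. Let $\Phi_i(G)$ be the propagator from the right to the left end of the $i$th cell under the option $G$, and let $\Phi_i(0)$ correspond to doing nothing. Duhamel's formula gives
\begin{equation}\label{eq_cell}
\Phi_i(0)=I+O(\nu\La^C),\qquad \Phi_i(G)-\Phi_i(0)=\rho\big(\pm\widehat G+O(\nu\La^C)\big).
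\end{equation}
For the options containing $\phi'$, one integrates by parts in the first order term, which produces the commutator with $A$. The higher order terms are $O(\La^C\rho^2\nu^{-2})$, and $\rho\le\nu^3$.

Fix the family, $k$ and $y$, and condition on the choices in the preceding blocks. The functional $y'=y\circ\Phi(s_-,s_*)$ is then fixed, and has norm at least $1/2$. By Lemma \ref{lem_alg}, there are generators $G_1,\dots,G_l$, $l\le N$, with
\[
|y'(\widehat G_1\cdots\widehat G_lZ^0)|\ge e^{-N}/2 .
\]
Consider the $2^l$ choices in which cell $i$ carries either $G_i$ or nothing for $i\le l$, and the other cells carry nothing. By \eqref{eq_cell}, the alternating sum of the corresponding values of $y(Z_b)$ is
\[
\rho^l\big(\pm y'(\widehat G_1\cdots\widehat G_lZ^0)+O(\nu\La^{CN})\big),
\]
and $\nu\La^{CN}=o(e^{-N})$. So for at least one choice,
\begin{equation}\label{eq_good}
|y(Z_b)|\ge\tfrac14(\rho/2e)^N\ge2\exp(-\La^{0.89}).
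\end{equation}
This choice has conditional probability $8^{-N}$. Hence the probability that \eqref{eq_good} fails in every block is at most $(1-8^{-N})^{9^N}\le\exp(-(9/8)^N)$.

There are at most $\exp(\La^C)$ possibilities for $L$, the $\xi_n$ and $k$. For each of them, the set of admissible $(\la_1,\dots,\la_L,y)$ has an $e^{-\La}$--net with at most $\exp(\La^C)$ points. Since $(9/8)^N$ exceeds every power of $\La$, some realization satisfies \eqref{eq_good}, for a suitable $b$, at every point of every net. The function $y(Z_b)$ is Lipschitz in $(\la_1,\dots,\la_L,y)$ with constant $\La^C$, and \eqref{eq_dual} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_corr}]
Use the perturbation of Lemma \ref{lem_random}. Let $\Pi$ be the projection to the modes $|\eta|\le\La^4$. We first solve the linear problem
\begin{equation}\label{eq_lin}
\cL_{\la_n}w_n+\la_nmX[I]U_n=\Pi g_n,\qquad w_n|_{\p J}=0,\qquad 1\le n\le L .
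\end{equation}
By linearity, assume that only one $g_n$ is nonzero, and that it equals $g(s)\cos\eta\cdot x$ with $|\eta|\le\La^4$. Put $k=\eta-\xi_n$, and let
\[
m=\sum_bt_b\phi_b(s)\cos k\cdot x,\qquad Z=\sum_bt_bZ_b .
\]
Then \eqref{eq_lin} consists of one ordinary differential equation for each link, which we solve with zero data at $s_-$. By variation of constants, all the solutions vanish at the right endpoint if $Z$ vanishes at all links other than $(n,\eta)$, and
\[
\theta\la_nZ_{n,\eta}V_n(s_-)=\int_J\Phi_{\la_n,\eta}(s_-,s)g(s)\,ds .
\]
Here $\Phi_{\la,\eta}$ is the propagator of $\p_s-A(s;\la,\eta)$, while $\theta=1$ if $k=0$ and $\theta=1/2$ otherwise. We have $|V_n(s_-)|\ge1/2$, and $\g V=\R^4$ for every $V\ne0$. So we can choose such a $Z$, linearly in $g$, with $|Z|\le C\sup|g|$. Apply Lemma \ref{lem_random} to an orthonormal basis of $\E$. We obtain a linear solution operator $(g_n)\mapsto(m,(w_n))$ for \eqref{eq_lin}, of norm at most $\exp(\La^{0.9})$ with respect to $\max_n\|\cdot\|_*$. The same bound holds for the sum of the absolute values of all the coefficients $t_b$.

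With $m$ and $w_n$ given by this operator, the map
\[
g_n\longmapsto f_n-\la_nmX[I](y_n+w_n)
\]
is a contraction of the ball $\max_n\|g_n\|_*\le2\exp(-\La^{0.93})$ into itself. At its fixed point, the left hand side of \eqref{eq_corr} equals $|(1-\Pi)g_n|\le e^{-\La^2}\|g_n\|_*$. Finally,
\[
\|m\|_{C^k}\le C_k\nu^{-k-1}\exp(\La^{0.9}-\La^{0.93}),
\]
so $m$ is negligible.
\end{proof}

\subsection{Solutions confined to a layer}

Let $\alpha\in(0,10^{-3})$ be a small absolute constant, to be fixed in the proof of Lemma \ref{lem_concave}. For a large integer $j$, put
\[
\La=\La_j=2^j,\qquad \ell=\frac1{20j^2},\qquad d=\La^{-\alpha},\qquad \delta=\La^{-0.03},\qquad r=s-\frac1j .
\]
The \emph{layers} $I_j=\{|r|\le7\ell\}$ are disjoint, and accumulate at $s=0$ from above. Notice that $\ell=\La^{-o(1)}$.

Fix cutoff functions with values in $[0,1]$: an even $\chi_0\in C_0^\infty(-2,2)$, equal to $1$ on $[-1,1]$, and $\chi_1\in C_0^\infty(2,7)$, equal to $1$ on $[3,6]$. Define a layered medium $\epsilon^0$ in $I_j$ as follows. For $|r|\le2\ell$, let $\epsilon^0=(1+d\chi_0(r/\ell))I$. For $|r|\ge2\ell$, let
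\begin{equation}\label{eq_twist}
c=1,\quad a=I+\chi_1(|r|/\ell)\big(d^2\,\mathbf e\mathbf e^T-d^4\,\mathbf e^\perp(\mathbf e^\perp)^T\big),\quad \mathbf e=(\cos|r|,\sin|r|).
\end{equation}
This is a weak waveguide between two twisted birefringent slabs, and $\|\epsilon^0-I\|_{C^k}\le C_kd\ell^{-k}$.

Put $r_i=4\ell+i\delta$ and $i_*=\lfloor\ell/\delta\rfloor$. Make the layered perturbation of Proposition \ref{prop_corr} in each of the short intervals centered at $r=0$ and at $r=\pm r_i$, $0\le i\le i_*$. Call the resulting medium $\epsilon^1$. We shall give the arguments for $r>0$. They apply to $r<0$ after the reflection $r\mapsto-r$, $(q,p)\mapsto(q,-p)$, since the lemmas below use only the size and the location of $\epsilon^1-\epsilon^0$.

We need a standard invariant cone argument.

\begin{lem}\label{lem_cone}
Let $\psi_1,\dots,\psi_k$ be vector valued $C^1$ functions on a compact interval, with $|\psi_i'-\sigma_i\psi_i|\le\gamma\max_l|\psi_l|$. Here $\gamma>0$, and the $\sigma_i$ are real continuous functions with $\sigma_i\ge\sigma_1+3\gamma$ for $i\ge2$. If $|\psi_1|=\max_l|\psi_l|>0$ at the right endpoint, then this holds everywhere, and $|(\log|\psi_1|)'-\sigma_1|\le\gamma$.
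\end{lem}

\begin{proof}
At a point where $|\psi_i|=|\psi_1|=\max_l|\psi_l|>0$ and $i\ge2$, the derivative of $\log(|\psi_i|/|\psi_1|)$ is at least $\gamma$. So the inequalities $|\psi_i|\le|\psi_1|$ persist as we move to the left. The last assertion then follows from the inequality for $\psi_1$, and it prevents $\psi_1$ from vanishing.
\end{proof}

The first link of each chain will be a guided wave.

\begin{lem}\label{lem_guided}
Let $\la^0\in[\La/2,3\La]$ and $\xi\in\Z^2_o$, with $\big||\xi|-\la^0\sqrt{1+d/2}\big|\le\La^{0.9}$. There are $\la$ with $|\la-\la^0|\le\La^{-\alpha/3}$, and a real solution of $V'=A(s;\la,\xi)V$ in $I_j$ for the medium $\epsilon^1$, such that, as a function of $r$,
\[
|V(0)|=1,\qquad |V|\le\La^C,\qquad |V(\pm r_1)|\le\exp(-\La\sqrt d\,\delta/4)\,|V(\pm r_0)| .
\]
\end{lem}

\begin{proof}
For $|\la-\la^0|\le1$, both $\beta^2=(1+d)\la^2-|\xi|^2$ and $\kappa^2=|\xi|^2-\la^2$ equal $(1+o(1))\la^2d/2$. Consider $D$ in the layer, restricted to the fields with tangential frequency $\xi$. Fix $0\ne\chi_2\in C_0^\infty(1/2,1)$ and set
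\[
e=\chi_2(r/\ell)\cos(\beta r)\cos(\xi\cdot x)\,(\xi^\perp,0),\qquad v=(e,\curl e/\la^0),
\]
with $\beta$ evaluated at $\la^0$. Since $\div e=0$, we get $\|(D-\la^0)v\|\le C\sqrt d\,\ell^{-1}\|v\|$. By the spectral theorem and \eqref{eq_weyl}, there is a real normalized eigenfunction, with eigenvalue $\la$ within $\La^{-\alpha/3}$ of $\la^0$, whose inner product with $v$ is at least $\La^{-2}\|v\|$. It has the form $v_\la[V\cos\xi\cdot x]$, where $V=(q,p)$ solves $V'=AV$ and $q(\pm7\ell)=0$.

As $\|A\|\le C\La$, we have $|V|\le\La^C$. Also $|V|\ge\La^{-C}$ at some point of $(\ell/2,\ell)$. On $[-\ell,\ell]$, outside the central short interval, $A$ is constant and $A^2=-\beta^2$. So the propagator on $[-\ell,\ell]$ is bounded by $\La^C$, and
\begin{equation}\label{eq_lower}
|V|\ge\La^{-C}\quad\text{on }[-\ell,\ell].
\end{equation}
We may thus normalize $|V(0)|=1$.

On $[2\ell,7\ell]$ we have $A=A_0+O(\La d^2)$, where $A_0$ is the matrix for the vacuum, so that $A_0^2=\kappa^2$. Put $\psi_{1}=\frac12(1-A_0/\kappa)V$ and $\psi_2=\frac12(1+A_0/\kappa)V$. Their lengths agree at $r=7\ell$, because $q$ vanishes there. Lemma \ref{lem_cone} applies with $\sigma_1=-\kappa$, $\sigma_2=\kappa$ and $\gamma=C\La d^{3/2}=o(\kappa)$. Since $\kappa\ge\La\sqrt d/3$ and $|V|\le2|\psi_1|\le Cd^{-1/2}|V|$, the last estimate follows.
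\end{proof}

The next lemma is the only place where birefringence is essential. It provides, for any prescribed rate of decay, a solution whose modulus is strongly log-concave.

\begin{lem}\label{lem_concave}
Let $\la\in[\La/3,4\La]$, $r_*\in[4\ell,5\ell]$ and $\sigma_0\in[\La\sqrt d/8,\La^{1+\alpha}]$. There is $\xi^*\in\R^2$, $|\xi^*|\le2\La^{1+\alpha}$, such that whenever $|\xi-\xi^*|\le\La^{0.9}$, the equation $V'=A(s;\la,\xi)V$ for the medium $\epsilon^1$ has a real solution on $|r-r_*|\le2\delta$ with
\[
|V(r_*)|=1,\qquad |V(r_*\pm\delta)|\le\exp(\mp\sigma_0\delta-\La^{0.945}),
\]
and with $|V(r')|\le\La|V(r)|$ for $r'\ge r$.
\end{lem}

\begin{proof}
Write $u\approx u'$ if $\La^{-C\alpha}\le u/u'\le\La^{C\alpha}$. In this proof $C$ is independent of $\alpha$, and we fix $\alpha$ so small that each of the finitely many exponents $C\alpha$ below is less than $10^{-3}$.

We first compute the eigenvalues of $A$ for the medium $\epsilon^0$. Write $\xi=|\xi|(\cos\vartheta,\sin\vartheta)$ and $\kappa^2=|\xi|^2-\la^2$. By \eqref{eq_A},
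\[
BQ=\kappa^2+W,\qquad W=(\xi\xi^T-\la^2)(a-I).
\]
By \eqref{eq_twist}, $\det W=b^2$ with $b=d^3\kappa\la$, and the trace of $W$ is
\[
\tau=\tau_+\cos^2(\vartheta-r)-\tau_-\sin^2(\vartheta-r),\quad
\tau_+=d^2\kappa^2+d^4\la^2,\quad \tau_-=d^4\kappa^2+d^2\la^2 .
\]
When $\tau>2b$, define $\zeta>1$ by $\zeta+\zeta^{-1}=\tau/b$. The eigenvalues of $A$ are then
\[
\pm\sigma,\quad \pm(\kappa^2+b\zeta^{-1})^{1/2},\qquad\text{where }\sigma=(\kappa^2+b\zeta)^{1/2}.
\]

Let $\zeta_0>1$ satisfy $\zeta_0+\zeta_0^{-1}=2+\La^{-0.02}$. Choose $\kappa>0$ so that $\kappa^2+d^3\kappa\la\zeta_0=\sigma_0^2$. Then $\kappa=(1+o(1))\sigma_0$, and $\tau_+/b\ge\kappa/(d\la)\to\infty$. We can therefore choose $\vartheta\in(r_*,r_*+\pi/2)$ so that $\zeta=\zeta_0$ at $r_*$. This defines $\xi^*$, and $\sigma=\sigma_0$ at $(r_*,\xi^*)$.

In the region $|r-r_*|\le2\delta$, $|\xi-\xi^*|\le\La^{0.9}$, we have $\kappa\approx\La$ and $b\approx\tau_\pm\approx\La^2$, as well as
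\[
|\p_r(\tau/b)|\le\La^{C\alpha},\qquad |\nabla_\xi(\tau/b)|\le\La^{-1+C\alpha}.
\]
Consequently $\tau/b-2=(1+o(1))\La^{-0.02}$ and $\zeta-1\approx\La^{-0.01}$ throughout the region. Moreover, $\p_r\tau=2((\tau_+-\tau)(\tau+\tau_-))^{1/2}\approx\La^2$. Differentiating the equation for $\zeta$, we get
\begin{equation}\label{eq_sigma}
\p_r\sigma\approx\La^{1.01},\qquad |\nabla_\xi\sigma|\le\La^{0.01+C\alpha}.
\end{equation}
In particular, $|\sigma(r_*,\xi)-\sigma_0|\le\La^{0.92}$.

The four eigenvalues are real and separated by at least $\La^{0.99-C\alpha}$. Their $r$--derivatives are at most $\La^{1.01+C\alpha}$, and $\|A\|+\|\p_rA\|\le\La^{1+C\alpha}$. By Lagrange's formula, the spectral projections $\Pi_i$ of $A$ satisfy $\|\Pi_i\|+\|\p_r\Pi_i\|\le\La^{0.06}$. Let $\Pi_1$ correspond to the smallest eigenvalue, $-\sigma$.

Let $V\ne0$ solve the equation for the medium $\epsilon^1$, with $V(r_*+2\delta)$ in the range of $\Pi_1$. As $\epsilon^1-\epsilon^0$ is negligible, Lemma \ref{lem_cone} applies to $\psi_i=\Pi_iV$ with $\gamma=\La^{0.1}$. Thus $|\psi_1|$ decreases, $|V|\le4|\psi_1|\le4\La^{0.06}|V|$, and after normalization,
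\[
\log|V(r)|=-\int_{r_*}^r\sigma\,dr'+O(\La^{0.1}).
\]
By \eqref{eq_sigma}, at $r=r_*\pm\delta$ this is at most $\mp\sigma_0\delta-\La^{0.95-C\alpha}+O(\La^{0.89})$.
\end{proof}

\begin{prop}\label{prop_layer}
Let $\la^0_1,\dots,\la^0_L\in[\La/2,3\La]$, $L\le\La^{1.01}$, have mutual distances at least $3\La^{-\alpha/3}$. There are numbers $\la_n$ with $|\la_n-\la_n^0|\le\La^{-\alpha/3}$, a medium $\epsilon^2$ in $I_j$, and real functions $\psi_n$ supported in the interior of $I_j$, with the following properties.
\begin{itemize}
\item[(i)] $\epsilon^2-\epsilon^1$ is negligible and vanishes for $|r|\le3\ell$.
\item[(ii)] The $\psi_n$ are trigonometric polynomials in $x$ and Lipschitz in $s$. For the medium $\epsilon^2$,
\[
\|v_{\la_n}[\psi_n]\|_{L^\infty}\le\La^C,\qquad \|\cL_{\la_n}\psi_n\|_{L^\infty}\le\exp(-\La^{1+\alpha/2}).
\]
\item[(iii)] For $|r|\le\ell$ we have $\psi_n=V_n\cos\xi_n\cdot x$, where $V_n$ is given by Lemma \ref{lem_guided}, and the family $(\la_n,\xi_n)$ is admissible.
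\end{itemize}
\end{prop}

\begin{proof}
We begin with the choice of tangential frequencies. Suppose that we are given $L$ discs of radius $\La^{0.9}$, with centers of modulus at most $2\La^{1+\alpha}$. Each disc contains at least $\La^{0.6}/2$ points of the grid $(1,0)+2\lfloor\La^{0.6}\rfloor\Z^2\subset\Z_o^2$. Choose successively in each disc a grid point which has so far been used least often. No point is used more than $1+2\La^{0.41}$ times, and each coordinate takes at most $3\La^{0.4+\alpha}$ values. So the chosen points satisfy the conditions for admissibility.

Apply this to the discs centered at $(\la_n^0\sqrt{1+d/2},0)$. Lemma \ref{lem_guided} gives the $\la_n$ and solutions $U_n^0=V_n^0\cos\xi_n^0\cdot x$. Define
\[
\Psi(r)=-\tfrac18\La\sqrt d\,(r-r_0)-\tfrac12\La^{1+\alpha}(r-r_0)^2 .
\]
For each $i$ with $1\le i\le i_*$, use Lemma \ref{lem_concave} with $\la=\la_n$, $r_*=r_i$, $\sigma_0=-\Psi'(r_i)$, and choose grid points in the resulting discs. We obtain an admissible family $(\la_n,\xi_n^i)_n$ and solutions $U_n^i=V_n^i\cos\xi_n^i\cdot x$. Normalize them by
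\[
|V_n^i(r_i)|=b_ne^{\Psi(r_i)},\qquad b_n=|V_n^0(r_0)|\le\La^C .
\]
Since $\Psi(r_i)\pm\Psi'(r_i)\delta=\Psi(r_{i\pm1})+\La^{0.94+\alpha}/2$, Lemma \ref{lem_concave} gives
\begin{equation}\label{eq_tails}
|V_n^i(r_{i\pm1})|\le b_n\exp(\Psi(r_{i\pm1})-\La^{0.94}).
\end{equation}
By Lemma \ref{lem_guided}, this bound also holds for $V_n^0(r_1)$.

Cut off $U_n^i$, $i\ge1$, within the short intervals centered at $r_{i-1}$ and $r_{i+1}$. Cut off $U_n^0$ within the one centered at $r_1$. The cutoffs can be taken with derivatives $O(\La^{10})$. The sum of the resulting functions is an exact solution outside the short intervals.

On the short interval at $r_i$, $0\le i\le i_*$, the sum is $U_n^i+y_n$, where $y_n$ comes from the at most two neighboring terms. After division by $b_ne^{\Psi(r_i)}$, the norms $\|y_n\|_*$ and $\|\cL_{\la_n}y_n\|_*$ are at most $\La^C\exp(-\La^{0.94})$, by \eqref{eq_tails}. Apply Proposition \ref{prop_corr} with $f_n=-\cL_{\la_n}y_n$. Replace $a$ by $a+mI$, and add $b_ne^{\Psi(r_i)}w_n$ to the sum. The error on this interval becomes at most $\La^Ce^{-\La^2}$, for every $n$.

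The last cutoff, at $r_{i_*+1}>5\ell$, is left uncorrected. By \eqref{eq_tails}, its error is at most
\[
\La^C\exp(-\La^{1+\alpha}\ell^2/2)\le\exp(-\La^{1+\alpha/2}).
\]
Doing the same for $r<0$, we obtain $\epsilon^2$ and $\psi_n$. The bound on $v_{\la_n}[\psi_n]$ follows from \eqref{eq_tails}, the upper bounds in the two lemmas, and $\|w_n\|_*\le1$.
\end{proof}

\subsection{Exchange of frequencies on a bounded time interval}

Fix $T\ge1$. Let $\mathcal O_T$ be the space of bounded holomorphic functions $R(t)$ on the complex disc $|t|<3T$, whose values are pairs of $L^2$ fields on $\Omega$ in our symmetry class. We require $R$ to be real for real $t$, with first component odd and second component even in $t$. The norm is the supremum. Below, $\omega$ runs over the positive multiples of $\pi/3T$.

\begin{lem}\label{lem_gap}
For $R\in\mathcal O_T$ and $\La\ge1$, there are real sources $F_\omega$, $\omega\ge\La$, supported in the spatial support of $R$, such that
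\[
R(t)=\sum_{\omega\ge\La}\widetilde S_\omega(t)F_\omega\quad\text{on }[-T,T],\qquad
\|F_\omega\|\le\exp(C_T\La-\omega^{0.96})\|R\| .
\]
\end{lem}

\begin{proof}
We work on $\R/6T\Z$, with two even functions of Gevrey order $1/0.97$. The function $\theta_0$ equals $1$ on $[-T,T]$ and is supported in $(-2T,2T)$. The function $\theta_1\ge0$ vanishes on $[-T,T]$ and equals $1$ on $[2T,4T]$. If $\|R\|=1$, the Fourier coefficients of $\theta_0R$ and of $\theta_1$ at $\pm\omega$ are at most $C_T\exp(-\omega^{0.96})$.

For trigonometric polynomials $Q$ with frequencies in $(-\La,\La)$, Tur\'an's inequality gives
\[
\int_0^{6T}|Q|^2\,dt\le e^{C_T\La}\int_{2T}^{4T}|Q|^2\,dt\le e^{C_T\La}\int_0^{6T}\theta_1|Q|^2\,dt,
\]
see \cite{Naz}. Hence multiplication by $\theta_1$, compressed to these polynomials, has an inverse of norm at most $e^{C_T\La}$. So there is a unique such $Q$, with vector coefficients of size at most $e^{C_T\La}$, for which $\theta_0R-\theta_1Q$ has no frequencies in $(-\La,\La)$.

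This difference equals $R$ on $[-T,T]$. By uniqueness, it inherits the parity, reality, symmetry and spatial support of $R$. Its Fourier series is the required one, since $(\omega-\La)^{0.96}\ge\omega^{0.96}-\La$ for $\omega\ge\La$.
\end{proof}

The frequencies $\la_n$ in Proposition \ref{prop_layer} cannot be prescribed exactly. This is compensated by interpolation. Let $\varsigma=\La^{-\alpha/4}$, and let $\mathcal I$ be the set of integers $i$ with $i\varsigma\in[2\La/3,5\La/2]$.

\begin{lem}\label{lem_interp}
Let $\la_i$, $i\in\mathcal I$, be real with $|\la_i-i\varsigma|\le\varsigma/4$, and let $\La\le\omega\le2\La$. If $\La$ is large, depending on $T$, there are real polynomials $l_{i,\omega}$ such that for complex $z,t$ with $|z-\omega|\le2$ and $|t|<3T$,
\[
|l_{i,\omega}(z)|\le\exp(\La^\alpha),\qquad
\Big\|\widetilde S_z(t)-\sum_il_{i,\omega}(z)\widetilde S_{\la_i}(t)\Big\|\le\exp(-\La^{1+\alpha/4}).
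\]
Moreover, $l_{i,\omega}=0$ for $i=\max\mathcal I$.
\end{lem}

\begin{proof}
Let $i_0$ be an integer nearest to $\omega/\varsigma$, and let $n=\lfloor\La/4\varsigma\rfloor$. Take the Lagrange polynomials for the nodes $\la_i$ with $|i-i_0|\le n$, and set the remaining $l_{i,\omega}$ equal to zero. We have $|z-\la_{i_0+k}|/\varsigma\le|k|+3/\varsigma$, and
\[
\prod_{|k|\le n}(|k|+3/\varsigma)\le(n!)^2\exp(C\varsigma^{-1}\log n).
\]
For $|k'|\le n$ we also have
\[
\prod_{|k|\le n,\ k\ne k'}\frac{|\la_{i_0+k}-\la_{i_0+k'}|}{\varsigma}\ge\prod_{|k|\le n,\ k\ne k'}\Big(|k-k'|-\frac12\Big)\ge\frac{(n!)^2}{Cn^2}.
\]
This gives the first estimate. By the Hermite--Genocchi formula, the interpolation errors for $\cos zt$ and $\sin zt$ are at most
\[
\frac{(n!)^2}{(2n+1)!}\,(3T\varsigma)^{2n+1}\exp(\La^\alpha+9T\La).
\]
Since $n\sim\La^{1+\alpha/4}/4$ and $3T\varsigma\to0$, the second estimate follows.
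\end{proof}

\subsection{Construction of the medium and of the waves}

Fix a large $j_0$, and put $\epsilon=I$ outside the layers $I_j$, $j\ge j_0$. It suffices to consider integers $T\ge1$. For each of them choose $j(T)\ge\max(j_0,T)$, so large that the estimates below hold for $j\ge j(T)$. The constants in these estimates do not depend on the choices made in earlier layers.

We define $\epsilon$ in $I_j$ by induction on $j$. At the same time, for every $T$ with $j(T)\le j$, we construct a field $u_j$ and an error $R_j\in\mathcal O_T$. Their dependence on $T$ is suppressed. The field $u_j$ will vanish below the layer $I_j$, so that $\cM u_j$ is not affected by the later steps. The error $R_j$ will be supported in $I_j$, with
\begin{equation}\label{eq_Rj}
\|R_j\|\le\exp(-\La_j^{1+\alpha/5}).
\end{equation}
Let $F^j_\omega$, $\omega\ge\La_{j+1}$, be the sources which Lemma \ref{lem_gap} associates with $R_j$ and $\La_{j+1}$. For $\La_j\le\omega<\La_{j+1}$, set
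\[
F_\omega=\sum_{j(T)\le j'<j}F_\omega^{j'} .
\]
This source is known before step $j$, and is supported in the earlier layers. By \eqref{eq_Rj} and the choice of $j(T)$, we have $\|F_\omega\|\le\exp(-\omega^{0.96})$. The aim of step $j$ is to achieve \eqref{eq_Rj} together with
\begin{equation}\label{eq_uj}
\cM u_j=R_j-\sum_{\La_j\le\omega<\La_{j+1}}\widetilde S_\omega F_\omega .
\end{equation}

\medskip
\noindent\emph{Confined solutions.}
Write $\La=\La_j$. Apply Proposition \ref{prop_layer} to all the numbers
\[
\Big(i+\frac T{8j}\Big)\varsigma,\qquad i\in\mathcal I,\quad j(T)\le j .
\]
Since $T\le j$, there are at most $2j\La^{1+\alpha/4}\le\La^{1.01}$ of them, and they are separated by $\varsigma/8j\ge3\La^{-\alpha/3}$. We get the medium $\epsilon^2$ and, for each $T$, frequencies $\la_i$ and functions $\psi_i$, $i\in\mathcal I$. The frequencies satisfy the hypothesis of Lemma \ref{lem_interp}.

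\medskip
\noindent\emph{Moving the sources to the center of the layer.}
Let $\epsilon'$ be the smooth medium on $\Omega$ which agrees with the one constructed so far for $r\ge0$, with $\epsilon^0$ for $-7\ell\le r\le0$, and with $I$ for $r\le-7\ell$. It equals $(1+d)I$ for $|r|\le\ell$, because the central perturbation is supported in $r<0$.

By \eqref{eq_weyl}, for each $\omega\in[\La,2\La)$ there is a circle $\Gamma_\omega$ centered at $\omega$, with radius in $[1,2]$, whose distance from the spectrum of $D$ for $\epsilon'$ is at least $\La^{-4}$. For $z\in\Gamma_\omega$, use the resolvent to solve $P_zv_{z,\omega}=F_\omega$ in the medium $\epsilon'$. Then
\[
\|v_{z,\omega}\|\le C\La^4\exp(-\La^{0.96}).
\]
Write the tangential components of $v_{z,\omega}$ as $q$ and $p^\perp$, and put $\varphi_{z,\omega}=(q,p)$. For $|r|<\ell$, the field $v_{z,\omega}$ solves the homogeneous Maxwell equations with constant scalar coefficients. So the Fourier coefficients of $\varphi_{z,\omega}$ satisfy $\varphi_\eta''=(|\eta|^2-(1+d)z^2)\varphi_\eta$ there. For $|r|\le\ell/2$, it follows that
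\begin{equation}\label{eq_modes}
\begin{aligned}
|\varphi_\eta(r)|&\le\La^C\|v_{z,\omega}\| &&\text{if }|\eta|\le\La^2,\\
|\varphi_\eta(r)|&\le e^{-|\eta|\ell/4}\|v_{z,\omega}\| &&\text{if }|\eta|>\La^2 .
\end{aligned}
\end{equation}

Let $\chi(r)$ be smooth, equal to $0$ for $r\le0$ and to $1$ for $r\ge\La^{-10}$, with $\chi'=O(\La^{10})$. In every medium which agrees with $\epsilon'$ for $r\ge0$,
\begin{equation}\label{eq_cut}
P_z(\chi v_{z,\omega})=F_\omega+\iota(\chi'\varphi_{z,\omega}).
\end{equation}
Let $\varphi^\flat_{z,\omega}$ be the part of $\varphi_{z,\omega}$ with $|\eta|\le\La^2$. Denote the mean value over $z\in\Gamma_\omega$ by $\langle\cdot\rangle_\omega$, and define
\[
W(t)=\sum_{\La\le\omega<2\La}\langle S_z(t)\chi v_{z,\omega}\rangle_\omega,\qquad
g_i=\sum_{\La\le\omega<2\La}\langle l_{i,\omega}(z)\chi'\varphi^\flat_{z,\omega}\rangle_\omega .
\]
Since $v_{\bar z,\omega}=\overline{v_{z,\omega}}$, the $g_i$ are real, and $W$ is real for real $t$. The $g_i$ are supported in the central short interval, and $\|g_i\|_*\le\exp(-\La^{0.96}/2)$. We have $\langle\widetilde S_z\rangle_\omega=\widetilde S_\omega$. Hence \eqref{eq_MS}, \eqref{eq_modes}, \eqref{eq_cut} and Lemma \ref{lem_interp} give
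\begin{equation}\label{eq_W}
\cM W=\sum_{\La\le\omega<2\La}\widetilde S_\omega F_\omega+\sum_{i\in\mathcal I}\widetilde S_{\la_i}\iota g_i+O\big(\exp(-\La^{1+\alpha/4})\big).
\end{equation}
The remainder is measured in $\mathcal O_T$ and is supported in $I_j$.

\medskip
\noindent\emph{Absorbing the sources.}
Apply Proposition \ref{prop_corr} on the central short interval, to the family of Proposition \ref{prop_layer}(iii), that is, for all $T$ and $i$ at once. Take $y_i=0$ and $f_i=\exp(\La^{0.95})g_i$, and replace $a$ by $a+mI$. This completes the definition of $\epsilon$ in $I_j$. As $m$ is supported in $r<0$, formula \eqref{eq_W} remains valid. By \eqref{eq_PL}, the fields $v_i=v_{\la_i}[\psi_i+w_i]$ are supported in $I_j$ and satisfy
\begin{equation}\label{eq_vi}
\|v_i\|\le\La^C,\qquad P_{\la_i}v_i=\exp(\La^{0.95})\,\iota g_i+O\big(\exp(-\La^{1+\alpha/2})\big).
\end{equation}
Let $i^+=\max\mathcal I$, so that $g_{i^+}=0$, and set
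\begin{equation}\label{eq_def_uj}
u_j=-W+\exp(-\La^{0.95})\sum_{i\in\mathcal I}S_{\la_i}v_i+\exp(-\sqrt\La)\,S_{\la_{i^+}}v_{i^+}.
\end{equation}
The terms containing $g_i$ in \eqref{eq_W} and \eqref{eq_vi} cancel, and we obtain \eqref{eq_uj} and \eqref{eq_Rj}. This completes the induction.

\medskip
\noindent\emph{Conclusion.}
In $I_j$ we have
\[
\|\epsilon-I\|_{C^k}\le C_k\big(2^{-\alpha j}j^{2k}+\exp(-\La_j^{0.4})\big),
\]
and $\epsilon=I$ near the boundary of $I_j$. So $\epsilon$ is smooth across $s=0$, and $\epsilon-I$ is as small in $C^\infty$ as we please if $j_0$ is large.

Fix $T$. By \eqref{eq_def_uj}, $\|\p_t^ku_j(t)\|\le C_{k,T}\La_j^{C+k}\exp(-\sqrt{\La_j})$ on $[-T,T]$. Thus
\[
u=\sum_{j\ge j(T)}u_j
\]
belongs to $C^\infty([-T,T];L^2)$, and it vanishes for $s<0$. On $[-T,T]$ we have
\[
\sum_jR_j=\sum_j\sum_{\omega\ge\La_{j+1}}\widetilde S_\omega F_\omega^j=\sum_\omega\widetilde S_\omega F_\omega,
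\]
with absolute convergence. Summing \eqref{eq_uj}, we get $\cM u=0$ for $|t|<T$.

Put $(E,H)=\p_tu$. Then $\epsilon E$ and $H$ are curls, so all the equations \eqref{eq_max} hold. By interior regularity for the systems $(\curl,\div\epsilon)$ and $(\curl,\div)$, if all time derivatives of $(E,H)$ belong to the Sobolev space of order $l$ in the space variables, then they belong to that of order $l+1$. Hence $(E,H)$ is smooth.

It remains to show that $\{s=0\}$ lies in the support. Fix $t$ and a disc $O\subset\T^2$, and consider the set $O\times\{\ell/2<r<\ell\}$ in the $j$th layer. There $u_{j'}=0$ for $j'<j$. The terms with $j'>j$ and the first two terms of \eqref{eq_def_uj} contribute at most $\La^C\exp(-\sqrt{2\La})$ to the $L^2$ norm of $\p_tu(t)$.

The last term of \eqref{eq_def_uj} is given there by a solution $V=(q,p)$ from Lemma \ref{lem_guided}, with $V''=-\beta^2V$ and $\beta\ell\to\infty$. So in $L^2(\ell/2,\ell)$ we have $\beta\|q\|\le C\|q'\|\le C\La\|p\|$, and likewise with $q$ and $p$ interchanged. By \eqref{eq_lower}, both norms are at least $\La^{-C}$. One of $|\cos\la_{i^+}t|$ and $|\sin\la_{i^+}t|$ is at least $1/2$, and $\int_O\cos^2(\xi\cdot x)\,dx\to|O|/2$ as $|\xi|\to\infty$. Therefore this term contributes at least $\La^{-C}\exp(-\sqrt\La)$, and it dominates for large $j$. So $(E,H)(t)$ does not vanish near any point of $\{s=0\}$. Theorem \ref{thm_main} is proved.

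\section{Proof of Theorem \ref{thm_control}}

Embed $\Omega$ in the interior of $M$, preserving orientation. Extend the metrics $g_\epsilon$ and $g_\mu$ of the medium in Theorem \ref{thm_main} to smooth metrics on $M$, equal to $g_0$ near $\p M$. This defines $\epsilon$ and $\mu$ on $M$.

Given $T$, let $u$ be the field constructed in Section 3 for an integer larger than $T$. Extended by zero, $\p_tu$ is a smooth solution of \eqref{eq_max} on $M\times[-T,T]$, which vanishes near $\p M$. Let $\mathcal Z$ be the linear span of the states $\p_t^ku(0)$, $k\ge1$. This is a nonzero space of smooth fields with compact support in the interior of $M$. It is invariant under the skew-adjoint generator of the Maxwell evolution, and it lies in the range of this generator. In particular, it is orthogonal to the static solutions.

The space $\mathcal Z$ is infinite dimensional. Otherwise its complexification would contain a nonzero time-harmonic solution, with nonzero frequency, vanishing near $\p M$. This is excluded by the unique continuation result recalled in Section 2.1.

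For $z\in\mathcal Z$, let $z(t)=(E_z,H_z)$, $t\in\R$, be the solution with $z(0)=z$ and $n\times E_z=0$. Green's formula gives
\begin{equation}\label{eq_green}
(u^f(0),z)=-\int_{-\infty}^0\int_{\p M}\langle f,H_z\rangle\,dS\,dt ,
\end{equation}
where $n$ is the exterior normal. For $|t|\le T$, the solution $z(t)$ is a linear combination of time derivatives of $u$, and so it vanishes near $\p M$. Hence $\mathcal Z\perp\cR_T$.

Suppose that $z\in\mathcal Z$ is orthogonal to $\cR_\infty$. By \eqref{eq_green}, $n\times H_z=0$ on $\p M\times\R_-$. Since $z$ lies in the domain of every power of the generator, the eigenfunction expansion
\[
z(t)=\sum_{\la\ne0}e^{i\la t}z_\la
\]
converges absolutely in the graph norm, which controls the tangential traces. Multiplying by $e^{-i\la t}$ and averaging over $(-T',0)$, $T'\to\infty$, we find that both tangential traces of each $z_\la$ vanish. The extension of $z_\la$ by zero to a slightly larger manifold is therefore a time-harmonic solution, and it vanishes by unique continuation. So $z=0$.

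Thus the orthogonal projection onto $\cR_\infty$ is injective on $\mathcal Z$. Since $\cR_T\subset\cR_\infty$, the image of $\mathcal Z$ is still orthogonal to $\cR_T$. It is an infinite dimensional subspace of $\cR_\infty$, and Theorem \ref{thm_control} follows.

\end{document}
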